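# Shock formation from arbitrarily small smooth data for the one-dimensional Euler–Poisson system for ions

Claude

*Autonomous unpublished manuscript*

**Abstract.** In dimensions two and three, small, localized, irrotational perturbations of equilibrium give global smooth solutions of the Euler–Poisson system for ions. We prove that on the line, for every positive ion temperature, there are smooth compactly supported data, arbitrarily small in any prescribed Sobolev space $H^N$, whose solutions form a shock in finite time. The data can also be taken small in $W^{N,p}$ for any $p>1$, and in $H^N$ with any weight of order less than $1/2$. The shock is produced by a small envelope soliton travelling at the ion thermal speed, which traps and compresses one family of characteristics.

## 1. Introduction

Consider ions with Boltzmann electrons on the line:

$$
n_t+(nu)_x=0,\qquad u_t+\big(\tfrac12u^2+K\log n+\phi\big)_x=0,\qquad -\phi_{xx}+e^\phi=n. \tag{1.1}
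$$

Here $K>0$ is the ratio of ion to electron temperature, and $(n,u,\phi)\to(1,0,0)$ at infinity. Write $U=(\eta,u)$ with $\eta=n-1$. "Smooth" means $U\in H^\infty$, and $T_*$ is the maximal time of smooth existence.

**Previous results.** The basic question is whether the dispersion created by the electric field prevents small solutions from forming shocks. For irrotational ion flows, Guo and Pausader [9] proved that it does in three dimensions, and Cui [5] proved it in two. The pressureless three-dimensional case is treated in [7]. For the *electron* system, small localized solutions are global even in one dimension, by Guo, Han and Zhang [8].

For (1.1), global smooth existence is posed as an open problem in [1, 2, 3]. Bae, Choi and Kwon [1] proved blow-up when the initial gradient is large, and Bae, Kim and Kwon [2] described the resulting singularities. The direct Riccati argument behind such criteria needs $|U_x|^2\gtrsim\|U\|_\infty$ at some point. By Landau's inequality, this never holds for data small in $C^2$. For small wave packets of amplitude $a$, Liu and Pu [14] justified the nonlinear Schrödinger (NLS) approximation for times $O(a^{-2})$.

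**Theorem 1.** *Fix $K>0$ and an integer $N\ge3$. There is a constant $C$ such that, for every sufficiently small $a>0$, there are Schwartz data $U^a_0$ with*

$$
|\partial_x^jU_0^a(x)|\le Ca\langle ax\rangle^{-N},\qquad 0\le j\le N, \tag{1.2}
$$

*whose solution satisfies*

$$
C^{-1}a^{-3}\log\tfrac1a\le T_*\le Ca^{-3}\log\tfrac1a,\qquad \sup_{t<T_*}\|U(t)\|_\infty\le Ca,\qquad \lim_{t\uparrow T_*}\inf_xu_x=-\infty. \tag{1.3}
$$

*Moreover, (1.3) holds for all smooth data in an $H^3$ neighbourhood of $U_0^a$.*

**Corollary 2.** *Let $K>0$, $N\in\mathbb N$, $1<p\le\infty$, $0\le\mu<1-1/p$ and $\varepsilon>0$. There are $U_0\in C_c^\infty(\mathbb R)$ with $\int U_0=0$ and*

$$
\|U_0\|_{H^N}+\sum_{j\le N}\|\langle x\rangle^\mu\partial_x^jU_0\|_{L^p}<\varepsilon
$$

*whose solution stays uniformly small while $u_x$ blows up in finite time.*

Thus small-data global regularity is false for (1.1) in every $H^N$. By taking planar solutions, it is also false on $\mathbb R\times\mathbb T^{d-1}$. The corollary covers the $L^{10/9}$ integrability used in [9], and all $L^2$ weights of order below half the dimension, the range used in [5].

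The data in Theorem 1 have $H^N$ size $\varepsilon\approx a^{1/2}$ and lifespan $\approx\varepsilon^{-6}\log(1/\varepsilon)$. So the $\varepsilon^{-8}$ lifespan conjectured in [10] for one-dimensional cubic flows does not extend to (1.1).

Our data are not small in $L^1$, and we claim no smallness in $\dot H^{-1}$. Global regularity under such stronger assumptions remains open.

**Outline.** There is one wave number whose group velocity equals the characteristic speed $\sqrt K$, and there the modulation equation is the focusing cubic NLS. An envelope soliton can therefore travel with the right-moving characteristics. It shifts their mean speed by a localized amount of order $a^2$. After we tune its velocity, these characteristics converge on its front flank at a rate $\sigma\approx a^3$.

At that location the gradient of a perturbation grows like $e^{2\sigma t}$. The main work is to show that the $L^2$ norm of the perturbation grows at most like $a^{-C}e^{\sigma t}$. The soliton then survives until an extremely small perturbation has become a shock.

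Averaged transport fields that change sign were used by Maspero and Murgante [16], and by Langella, Maspero, Murgante and Terracina [11], to obtain Sobolev norm growth on the circle, without singularity formation. Horizons carried by solitons are familiar in optics [17].

Constants depend only on $K$, except in Section 7, where they may also depend on $N$. We write $O(a^\infty)$ for a quantity that is $O(a^l)$ for every $l$.

## 2. A breaking criterion

System (1.1) is symmetrizable hyperbolic with a lower-order nonlocal term. We use its standard local theory [12] (see also [3]). Smooth data with $\inf n>0$ have a unique smooth solution. It continues as long as $\|(\log n,u)\|_{W^{1,\infty}}$ stays bounded. On compact subintervals of $[0,T_*)$, it depends continuously in $W^{1,\infty}$ on the data in $H^3$.

Put

$$
g=\sqrt K,\qquad \partial_\pm=\partial_t+(u\pm g)\partial_x,\qquad r_\pm=u\pm g\log n,\qquad y_\pm=n^{-1/2}\partial_xr_\pm .
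$$

Lax's computation [13, 1] gives

$$
\partial_\pm r_\pm=-\phi_x,\qquad \partial_\pm\log n=-\partial_xr_\mp,\qquad \partial_\pm y_\pm=-\tfrac12n^{1/2}y_\pm^2+n^{-1/2}(n-e^\phi). \tag{2.1}
$$

By the maximum principle, $\|\phi\|_{W^{2,\infty}}\lesssim\|U\|_\infty$ when $\|U\|_\infty\le\frac12$. In that case

$$
\partial_\pm y_\pm\le-\tfrac14y_\pm^2+C\|U\|_\infty. \tag{2.2}
$$

**Lemma 3.** *Let $b>0$. Suppose $\min_\pm\inf_xy_\pm(t_0)\le-b$ and $\|U(t_0)\|_\infty$ is small enough in terms of $b$. Then $T_*\le t_0+8/b$. Moreover, $\|U(t)\|_\infty\le C_b\|U(t_0)\|_\infty$ on $[t_0,T_*)$, and $\inf_xu_x\to-\infty$ as $t\uparrow T_*$.*

*Proof.* The first equation in (2.1) and Gronwall's inequality give the bound on $U$ for $t\le t_0+8/b$, as long as the solution exists. By (2.2), $\partial_\pm y_\pm\le-y_\pm^2/8$ wherever $|y_\pm|\ge b$. Hence $T_*\le t_0+8/b$, both $y_\pm$ are bounded above, and $\min_\pm\inf y_\pm$ is nonincreasing. By the continuation criterion it tends to $-\infty$. Finally, $2u_x=n^{1/2}(y_++y_-)$. ∎

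## 3. An approximate envelope soliton

Write (1.1) as $U_t+\partial_x\mathcal F=0$, with $\mathcal F=(nu,\frac12u^2+K\log n+\phi)$. The linear part of $\mathcal F$ has symbol

$$
M(\xi)=\begin{pmatrix}0&1\\c(\xi)^2&0\end{pmatrix},\qquad c(\xi)=\Big(K+\frac1{1+\xi^2}\Big)^{1/2}.
$$

Its eigenvalues are $\pm c(\xi)$, with eigenvectors $e_\pm(\xi)=(1,\pm c(\xi))$. Put $\lambda(\xi)=\xi c(\xi)$. For $k>0$ and $s=(1+k^2)^{-1}$,

$$
c\lambda'=K+s^2,\qquad \lambda'^2-K=\frac{s(s^3+2Ks-K)}{K+s}.
$$

So there is a unique $k_*>0$ with $\lambda'(k_*)=g$. It satisfies

$$
s^3=K(1-2s),\qquad 0<s<\tfrac12,\qquad \lambda''(k_*)<0. \tag{3.1}
$$

For $k$ near $k_*$, set

$$
v=\lambda'(k),\quad d=-\tfrac12\lambda''(k)>0,\quad \omega=\lambda(k)+da^2,\quad \nu=\omega-vk>0,
$$

and let $\theta=kx-\omega t$ and $X=a(x-vt)$. On functions of $(\theta,X)$,

$$
\partial_x=D:=k\partial_\theta+a\partial_X,\qquad \partial_t=-\nu\partial_\theta-vD.
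$$

Write $f=\sum f_{[m]}(X)e^{im\theta}$ and $p=-ia\partial_X$. On the $m$-th harmonic, $D=i\xi$ with $\xi=mk+p$. Let $\mathcal S$ be the Schwartz space on $\mathbb T\times\mathbb R$. Put

$$
Q=\operatorname{sech}X,\qquad L_+=1-\partial_X^2-6Q^2,\qquad L_-=1-\partial_X^2-2Q^2.
$$

The $L^2$ kernels of $L_+$ and $L_-$ are spanned by $Q'$ and $Q$ respectively.

The next construction is of the type classical for small breathers [18].

**Proposition 4.** *There are real functions $\bar U=(\bar n-1,\bar u)$ and $\bar\phi$, depending smoothly on $(a,k)$ near $(0,k_*)$ with values in $\mathcal S$, such that*

$$
\bar U_t+\partial_x\mathcal F(\bar U,\bar\phi)=\partial_xR,\qquad -\bar\phi_{xx}+e^{\bar\phi}-\bar n=\tilde R. \tag{3.2}
$$

*The errors $R,\tilde R$ and their parameter derivatives are $O(a^\infty)$ in $\mathcal S$. The coefficient of $a^j$ in $(\bar U,\bar\phi)$ contains only harmonics $|m|\le j$, and for some $\alpha(k)>0$,*

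$$
(\bar U,\bar\phi)=2a\alpha Q(X)\cos\theta\,(1,c(k),s)+O(a^2).
$$

*Proof.* We first work with formal series in $a$, expanding all multipliers in $p$. The Poisson equation determines $\phi$, and then $\mathcal F=MU+\mathcal N(U)$ with $\mathcal N$ at least quadratic. We solve the integrated equations

$$
\big(M(mk+p)-c_m\big)U_{[m]}+\mathcal N(U)_{[m]}=0, \tag{3.3}
$$

where $c_0=v$ and $c_m=v+m\nu/(mk+p)$ for $m\ne0$.

At $a=p=0$ we have $c_m=c(k)$ for $m\neq0$. Since $0<v<c(0)$ and $c$ is strictly decreasing on $(0,\infty)$, the matrices in (3.3) are invertible except on the $e_+$ components of harmonics $\pm1$. Call these components $aA(X)$ and $a\overline{A(X)}$. All other components are $O(a^2)$ and are determined recursively, with coefficients that are differential polynomials in $A,\bar A$.

Write $c=c(k)$ and

$$
s_2=\frac1{1+4k^2}=\frac s{4-3s},\qquad b_0=2K+s+s^2,\qquad b_2=2K+3s-s^2s_2.
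$$

To leading order, harmonics $0$ and $2$ of $(\eta,u,\phi)$ are $a^2|A|^2(\eta_0,u_0,\phi_0)$ and $a^2A^2(\eta_2,u_2,\phi_2)$, where

$$
\begin{aligned}
\eta_0&=-\frac{b_0}{K+1-v^2},&u_0&=v\eta_0-2c,&\phi_0&=\eta_0-s^2,\\
\eta_2&=\frac{b_2}{2(s-s_2)},&u_2&=c(\eta_2-1),&\phi_2&=s_2(\eta_2-\tfrac12s^2).
\end{aligned}
$$

The remaining equation, multiplied by $a^{-3}(k+p)$, is

$$
-d(1-\partial_X^2)A+\Gamma|A|^2A+\sum_{j\ge1}a^j\mathcal P_j(A)=0. \tag{3.4}
$$

Here the $\mathcal P_j$ are differential polynomials, and

$$
\begin{aligned}
\frac{2c}k\Gamma&=s(\eta_0+\eta_2)+2c(u_0+u_2)-s^2(\phi_0+\phi_2)+K-\tfrac12s^4\\
&=\frac{b_2^2}{2(s-s_2)}-\frac{b_0^2}{K+1-v^2}-5K-6s+\tfrac12s^4(1+s_2).
\end{aligned}
$$

We claim that $\Gamma>0$ at $k_*$, where $v^2=K$. By (3.1) and $s_2\le2s/5$,

$$
b_2^2\ge(2K+3s)^2-\tfrac45s^3(2K+3s)\ge4K^2+Ks(9+4s)+9s^2.
$$

Also $\frac1{2(s-s_2)}\ge\frac{4+s+s^2}{6s}$. Multiplying, and comparing the coefficients of $K^2$, $K$ and $1$ for $s\le\frac12$, gives

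$$
\frac{b_2^2}{2(s-s_2)}\ge4K^2+K(5+4s+4s^2)+6s+s^2(1+s)^2=b_0^2+5K+6s.
$$

This proves the claim.

Put $\alpha^2=2d/\Gamma$. Then $\alpha Q$ solves (3.4) at leading order. At each higher order we must invert $L_+$ on the real part and $L_-$ on the imaginary part. All operations in (3.3) preserve the class of functions with real Fourier transform, that is, with even real part and odd imaginary part. On Schwartz functions of this class both inversions are possible. So (3.4) is solvable to all orders, smoothly in $k$.

Finally, write the formal solution as $U_{[0]}+D\Psi$, where $\Psi_{[0]}=0$. By Borel's lemma, realize $U_{[0]},\Psi,\phi$ as smooth $\mathcal S$-valued functions of $(a,k)$. Then $\bar U=U_{[0]}+D\Psi$ satisfies (3.2) with $R=\mathcal F-v\bar U-\nu\partial_\theta\Psi$. ∎

## 4. The horizon

Define, with all quantities evaluated at $k_*$,

$$
\beta=\alpha^2\Big(u_0+\frac{2c^2}{c-g}\Big)=\alpha^2gb_0\Big(\frac2s-1\Big)>0.
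$$

The second equality uses $c^2-g^2=s$ and $c(c+g)=b_0$. **From now on $k=k(a)$ is fixed by**

$$
v=\lambda'(k)=g+\tfrac23\beta a^2.
$$

Let $\kappa_+=-\beta(Q^2)'$ and $\kappa_-=0$. The maximum of $\kappa_+$ is attained at the point $X_*>0$ where $Q^2=\frac23$. Put

$$
\sigma=a^3\kappa_+(X_*).
$$

Bars denote the objects of Section 2 formed from $\bar U$.

**Lemma 5.** *There are functions $W=X+O(a^2)$ and $\ell_\pm=O(a)$, with $x$-derivatives $O(a)$, such that*

$$
\bar\partial_+W=a^3\beta\big(Q^2(W)-\tfrac23\big)+O(a^4), \tag{4.1}
$$

$$
\bar\partial_\pm\ell_\pm-\tfrac12\partial_x\bar r_\pm=a^3\kappa_\pm(X)+O(a^4). \tag{4.2}
$$

*Proof.* For each sign, take $Y_\pm=X/a+\chi$ with $\chi=a\chi_1+a^2\chi_2+a^3\chi_3$ and $\chi_j\in\mathcal S$ of zero $\theta$-mean. Then

$$
\bar\partial_\pm Y_\pm=-\nu\partial_\theta\chi+(\bar u\pm g-v)(1+D\chi).
$$

At order $a^j$, the function $\chi_j$ enters through $k_*(\pm g-c)\partial_\theta\chi_j$. Since $c>g$, we can choose it to cancel all nonzero harmonics. This gives

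$$
\bar\partial_\pm Y_\pm=\pm g-v+a^2f_\pm(X)+a^3\tilde f_\pm(X)+O_{\mathcal S}(a^4),
$$

with Schwartz functions $f_\pm,\tilde f_\pm$. For the plus sign, $k_*\partial_\theta\chi_1=2c\alpha Q\cos\theta/(c-g)$, so $f_+=\beta Q^2$. Thus $W=aY_+$ satisfies (4.1).

Differentiating in $x$ gives

$$
\bar u_x+\bar\partial_\pm\log\partial_xY_\pm=a^3f_\pm'+O(a^4).
$$

As in (2.1), $\frac12\partial_x\bar r_\pm=\bar u_x+\bar\partial_\pm\log\bar n^{1/2}+O(a^\infty)$. Hence (4.2) holds with

$$
\ell_+=\log\frac{\bar n^{1/2}}{\partial_xY_+},\qquad \ell_-=\log\frac{\bar n^{1/2}}{\partial_xY_-}-\frac{a^2f_-}{2g}.\qquad∎
$$

## 5. The resolvent estimate

For a perturbation $w=\psi_x$, the linearized equation is

$$
\psi_t+JH\psi_x=0,\qquad J=\begin{pmatrix}0&1\\1&0\end{pmatrix},\qquad H=\begin{pmatrix}K/\bar n+G&\bar u\\\bar u&\bar n\end{pmatrix}, \tag{5.1}
$$

where $G=(e^{\bar\phi}-\partial_x^2)^{-1}$. The operator $H$ is self-adjoint and positive definite. On the cylinder $\mathbb T_\theta\times\mathbb R_X$, the operator in (5.1) becomes

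$$
\mathcal T=-\nu\partial_\theta+(JH-v)D.
$$

In this section $\|\cdot\|$ is the norm of $L^2(d\theta\,dX)$.

**Proposition 6.** *There is $C_0$ such that, for all small $a$, all $z$ with $\sigma\le\operatorname{Re}z\le a^{1/2}$ and $|\operatorname{Im}z|\le\nu/2$, and all $\psi\in H^1(\mathbb T\times\mathbb R)$,*

$$
\|\psi\|\le a^4\|D\psi\|+a^{-C_0}\|(z+\mathcal T)\psi\|.
$$

We need the known fact that the cubic NLS soliton has no internal modes. We include a proof, using the factorization of [4, 15].

**Lemma 7.** *Suppose $f_1,f_2\in L^2(\mathbb R)$, $\zeta\in\mathbb C$, $\zeta f_1=iL_-f_2$ and $\zeta f_2=iL_+f_1$. Then $f_1\in\mathbb CQ'$ and $f_2\in\mathbb CQ$.*

*Proof.* The case $\zeta=0$ is clear. Let $S=Q\partial_XQ^{-1}$. Using $Q'^2=Q^2-Q^4$, one checks that

$$
S^*S=L_-,\qquad SS^*=1-\partial_X^2,\qquad SL_+S^*=L_-^2.
$$

Hence $S^2L_+L_-=(1-\partial_X^2)^2S^2$. Since $L_+L_-f_2=-\zeta^2f_2$, the $L^2$ function $S^2f_2$ solves a constant-coefficient equation and so vanishes. Thus $f_2\in\operatorname{span}(Q,XQ)\subset\ker L_+L_-$. If $\zeta\ne0$, it follows that $f_2=f_1=0$. ∎

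### Proof of Proposition 6

If the proposition fails, there is a sequence $a\to0$, with corresponding $z$ and $\psi$, such that

$$
\|\psi\|=1,\qquad \|D\psi\|\le a^{-4},\qquad (z+\mathcal T)\psi=O(a^\infty).
$$

We pass to subsequences freely, and assume $z\to i\tau$.

**Step 1. Structure of the operator.** Write $JH=M+V$ and $\mathcal T=\mathcal T_0+VD$. The multiplier $z+\mathcal T_0$ has eigenvectors $e_\pm(\xi)$ and eigenvalues $z+i\Phi_\pm$, where

$$
\Phi_\pm(m,p)=\pm\lambda(\xi)-vp-m\omega=\pm h(\xi)-\Big(\frac\omega k\mp g\Big)(\xi-\vartheta_\pm p). \tag{5.2}
$$

Here $h(\xi)=\lambda(\xi)-g\xi$ is bounded and $\vartheta_\pm=\nu/(\omega\mp gk)$. As $a\to0$, we have $\vartheta_+\to1$ and $\vartheta_-\to\vartheta\in(0,1)$.

Let $\Phi^0_\pm$ denote the limits of $\Phi_\pm$, and put

$$
\Sigma=\{p\in\mathbb R:\ \tau+\Phi^0_\pm(m,p)=0\text{ for some }m\text{ and some sign}\}.
$$

For bounded $p$, only finitely many $m$ contribute. By analyticity, $\Sigma$ is locally finite.

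Let $L^2_\pm$ have norm $\|f\|_\pm=\|\langle X\rangle^{\pm2}f\|$. The Neumann series for $G$ gives an expansion $V\sim\sum_{j\ge1}a^jV_j$, with $k$ as a parameter. Each $V_j$ is a finite sum of products of $(1-D^2)^{-1}$ and multiplications by elements of $\mathcal S$. The expansion holds in the norm $L^2_-\to L^2_+$, also after commuting with $\partial_X$. Moreover:

- $V_j$ shifts $m$ by at most $j$, and $V_1$ shifts it by exactly $\pm1$.
- The part of $V$ that shifts $p$ by more than a fixed amount is $O(a^\infty)$.
- $\langle D\rangle^{-1/2}V\langle D\rangle^{1/2}=O(a)$ on $L^2$.

**Step 2. Localization in frequency.** Call a branch *elliptic* on a set of points $(m,p)$ if $|z+i\Phi_\pm|\gtrsim\langle\xi\rangle$ there, uniformly in $a$. Call the set elliptic if both branches are. Let $E^{l,\delta}$ be the set of points within distance $l$ in $m$ and $\delta$ in $p$ of $E$. For elliptic $E$ and fixed $l,\delta$, the equation gives

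$$
\|\langle D\rangle1_E\psi\|\lesssim a\|1_{E^{l,\delta}}D\psi\|+a^{l-4}.
$$

Iterating $l$ times shows that $\|\langle D\rangle1_E\psi\|\lesssim a^{l-4}$ whenever $E^{l^2,\delta}$ is elliptic for some fixed $\delta>0$. Up to $O(a^{l-4})$, the commutator $[1_S,V]D\psi$ involves only frequencies in $S^{l,\delta}\cap(S^c)^{l,\delta}$. Therefore

$$
S^{2l^2,\delta}\cap(S^c)^{2l^2,\delta}\ \text{elliptic}\quad\Longrightarrow\quad(z+\mathcal T)1_S\psi=O(a^{l-4}). \tag{5.3}
$$

A thin strip $\mathbb Z\times(p_1-\delta,p_1+\delta)$ with $p_1\notin\Sigma$ is elliptic. So $(z+\mathcal T)1_I(p)\psi=O(a^\infty)$ for every interval $I$ whose endpoints are not in $\Sigma$.

**Step 3. Large $|p|$.** Take a large fixed $P$ with $\pm P\notin\Sigma$. Cut each of the regions $p>P$ and $p<-P$ into three sectors, along the lines $\xi/p=\vartheta/2$ and $\xi/p=(1+\vartheta)/2$. By (5.2), for $P$ large, (5.3) applies to each sector with $l=12$.

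The two sectors with $\xi/p<\vartheta/2$ have elliptic neighbourhoods, so $\psi\to0$ there. On any other sector $S$, one branch is elliptic, $\xi$ has a fixed sign, and $|\xi|\ge1$.

Write $f=1_S\psi=f_+e_++f_-e_-$, so that $(z+\mathcal T)f=O(a^8)$. Since $H$ is self-adjoint, $\operatorname{Re}\langle\mathcal Tf,-iJDf\rangle=0$. Hence

$$
\Big|\sum_m\int\lambda(\xi)\big(|\hat f_+|^2-|\hat f_-|^2\big)\Big|\approx|\langle f,-iJDf\rangle|\lesssim\frac{a^8\|Df\|}{\operatorname{Re}z}\lesssim a.
$$

The elliptic component $f_\iota$ satisfies

$$
\|\langle D\rangle^{1/2}f_\iota\|\lesssim a^8+a\|\langle D\rangle^{1/2}f\|.
$$

Since $\lambda(\xi)$ has one sign on $S$, these two bounds give $\|\langle D\rangle^{1/2}f\|^2\lesssim a$. Thus $1_{|p|>P}\psi\to0$.

**Step 4. Reduction to a local norm.** By Steps 2 and 3, there is $p_0\in\Sigma$ such that $\|1_I\psi\|\gtrsim1$ for a short interval $I$ centred at $p_0$ and containing no other point of $\Sigma$. Replace $\psi$ by $1_I\psi$. Put $w=D\psi$ and $R_0=1_I(z+\mathcal T_0)^{-1}$. Then

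$$
\psi=-R_0Vw+O(a^\infty),\qquad w=-DR_0Vw+O(a^\infty). \tag{5.4}
$$

Since $\|R_0\|\lesssim a^{-3}$, we have $\|w\|_-\gtrsim a^2$. Renormalize so that

$$
\|w\|_-=1.
$$

The errors remain $O(a^\infty)$, and $\|\psi\|$ and $\|w\|$ remain bounded by powers of $1/a$.

The symbols of $R_0$ and $DR_0$ are meromorphic in $p$ near $p_0$. They have finitely many poles $p_j\to p_0$, none of them real. After the principal parts are subtracted, they are uniformly bounded on $I$, by Cauchy's formula. The multiplier $(p-p_j)^{-1}$ has a convolution kernel in $X$ bounded by $1/a$. So any component with simple poles satisfies

$$
\|\text{multiplier}\|_{L^2_+\to L^2_-}\lesssim1+a^{-1}\sum_j|\text{residue at }p_j|. \tag{5.5}
$$

Below we use freely that smooth compactly supported multipliers $b(p)$ are uniformly bounded on $L^2_\pm$, and that

$$
\|(b(p)-b(0))f\|_\pm\lesssim a\|\partial_Xf\|_\pm. \tag{5.6}
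$$

When $p_0=0$, the unweighted form of (5.6) also holds for $b=1_I$.

**Step 5. The case $(\tau,p_0)\ne(0,0)$.** A multiple zero of $\tau+\Phi^0_\pm(m,\cdot)$ requires the plus branch and $\xi=\pm k_*$. It follows that $\tau=\nu^0(m\mp1)$, where $\nu^0=\lim\nu$. Since $|\tau|\le\nu^0/2$, this forces $\tau=0$, $m=\pm1$ and $p=0$. So in the present case all zeros at $p_0$ are simple, and all residues are $O(1)$.

No two consecutive harmonics have poles. Otherwise, with $k=k_*$,

$$
\iota'\lambda(\xi+k)=\iota\lambda(\xi)+\lambda(k)
$$

for some $\xi$ and signs $\iota,\iota'$. The function $\lambda$ is odd, increasing, and strictly subadditive on $(0,\infty)$. Hence $(\xi,\iota')=(0,+)$ or $(\xi,\iota)=(-k,+)$. In either case one of the two zeros is multiple, which was excluded.

Let $\Pi$ project onto the harmonics with poles. Then $\Pi V_1\Pi=0$, and (5.4)–(5.5) give

$$
\|(1-\Pi)w\|_-\lesssim a,\qquad \|\Pi w\|_-\lesssim a^{-1}\big(a\|(1-\Pi)w\|_-+a^2\big)\lesssim a.
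$$

This contradicts $\|w\|_-=1$.

**Step 6. The case $\tau=p_0=0$ with $|z|/a^2\to\infty$.** When $\tau=p_0=0$, poles occur only for $m=0$, and for $m=\pm1$ on the plus branch. Write $w=w_c+w_n$, where

$$
w_c=\sum_\pm e^{\pm i\theta}e_+(\pm k+p)B_\pm(X)
$$

is the $e_+$ part of harmonics $\pm1$.

For $m=0$, the poles satisfy $|p_j|\lesssim|z|$. The residues of $R_0$ there are $O(1)$. Those of $DR_0$ are $O(|z|)$, because of the factor $\xi=p$. Therefore

$$
\|w_n\|_-\lesssim a+|z|. \tag{5.7}
$$

For $m=\pm1$, we have $\Phi_+(\pm1,p)=\mp d(a^2+p^2)+O(p^3)$. If $|z|/a^2\to\infty$, each of these harmonics has two simple poles, with residues $O(|z|^{-1/2})$. Since $V_1w_c$ has no harmonics $\pm1$,

$$
\|w_c\|_-\lesssim\frac{a\|w_n\|_-+a^2}{a|z|^{1/2}}\lesssim\frac a{|z|^{1/2}}+|z|^{1/2}\to0.
$$

This is again a contradiction.

**Step 7. The case $\tau=p_0=0$ with $z=da^2\zeta$ and $\zeta$ convergent.** Note that $\operatorname{Re}\zeta\gtrsim a$. Put $B=(B_+,B_-)$ and $\Lambda=1+\|\partial_XB\|$. Estimate (5.7) still holds. Applying the same argument to the $X$-derivative of (5.4), we obtain

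$$
\|B\|_-\approx1,\qquad \|w_n\|_-\lesssim a,\qquad \|\partial_Xw_n\|_-\lesssim a\Lambda.
$$

On harmonics $m=0,\pm2$ we have $DR_0=(M-c_m)^{-1}(1_I-zR_0)$. There $zR_0$ is $O(a)$ from $L^2_+$ to $L^2_-$, by (5.5). Using (5.6), we get

$$
\begin{aligned}
w_{[m]}&=-a(M-c_m)^{-1}(V_1w_c)_{[m]}+O_{L^2_-}(a^2\Lambda),\qquad m=0,\pm2,\\
(Vw)_{[\pm1]}&=(aV_1w_n+a^2V_2w_c)_{[\pm1]}+O_{L^2_+}(a^3\Lambda),
\end{aligned}
$$

with all multipliers on the right evaluated at $p=0$. Only harmonics $0,\pm2$ of $w_n$ enter the second line.

These relations are the linearization of the computation that produced $\Gamma|A|^2A$ in (3.4), taken at $A=\alpha Q$ in the direction $(a\,\delta A,a\,\delta\bar A)=(B_+,B_-)$. So $k$ times the $e_+$ component of $(Vw)_{[\pm1]}$ is

$$
a^2\Gamma\alpha^2Q^2(2B_\pm+B_\mp)+O_{L^2_+}(a^3\Lambda).
$$

Now apply $D$ and a smooth cutoff equal to $1$ on $I$ to $(z+\mathcal T)\psi=O(a^\infty)$, and take the $e_+$ components of harmonics $\pm1$. Since $\Gamma\alpha^2=2d$, the result is

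$$
\zeta B-i\sigma_3L_aB=f,\qquad f=O_{L^2_+}(a\Lambda)+O_{L^2}(a^\infty). \tag{5.8}
$$

Here $\sigma_3=\operatorname{diag}(1,-1)$, and

$$
(L_aB)_\pm=(1+\Delta_\pm)B_\pm-2Q^2(2B_\pm+B_\mp),\qquad \Delta_\pm=\frac{\lambda(k)\pm vp-\lambda(k\pm p)}{da^2}.
$$

The operator $L_a$ is symmetric. On $I$, the multipliers $\Delta_\pm$ are comparable to $-\partial_X^2$, and they converge to it on test functions.

Pair (5.8) with $L_aB=i\sigma_3(f-\zeta B)$ and take real parts. Since $\operatorname{Re}\langle f,i\sigma_3f\rangle=0$,

$$
\operatorname{Re}\zeta\;|\langle L_aB,B\rangle|\lesssim|\langle f,\sigma_3B\rangle|\lesssim a\Lambda.
$$

Thus $\|B\|_{H^1}^2\lesssim\Lambda+\|B\|_-^2$, and $B$ is bounded in $H^1$. A subsequence converges weakly in $H^1$, and strongly in $L^2_-$, to some $B^\infty\ne0$. Passing to the limit in (5.8) and applying Lemma 7 gives constants $\mu_1,\mu_2$ with

$$
B_+^\infty+B_-^\infty=\mu_1Q',\qquad B_+^\infty-B_-^\infty=\mu_2Q. \tag{5.9}
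$$

**Step 8. Excluding the symmetry modes.** Let $\mathcal L=-\nu\partial_\theta+D(JH-v)$, so that $\mathcal T^*J=-J\mathcal L$. Using the two-parameter family of Proposition 4, define

$$
Z_1=\partial_\theta\bar U,\quad Z_2=\partial_X\bar U,\quad Z_3=(\partial_a+a^{-1}X\partial_X)\bar U,\quad Z_4=(\partial_k+a^{-1}X\partial_\theta)\bar U.
$$

All four derivations commute with $D$ and $\partial_\theta$. Applying them to (3.2) shows that, modulo $O(a^\infty)$,

$$
\mathcal LZ_1=\mathcal LZ_2=0,\qquad \mathcal LZ_3=(\partial_a\nu)Z_1,\qquad \mathcal LZ_4=(\partial_k\nu)Z_1+(\partial_kv)(kZ_1+aZ_2).
$$

We have $z\langle\psi,JZ_j\rangle=\langle\psi,J\mathcal LZ_j\rangle+O(a^\infty)$ and $|z|\gtrsim a^3$. Hence $\langle\psi,JZ_j\rangle=O(a^\infty)$, first for $j=1,2$ and then for $j=3,4$.

Next, $\|\psi\|_-\lesssim1$. For $m\ne0$ this follows from $\psi_{[m]}=w_{[m]}/(i\xi)$, and for $m=0$ from (5.4)–(5.5). Also $\psi_{[\pm1]}\to\pm B_\pm^\infty e_+/(ik_*)$ in $L^2_-$, while

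$$
Z_3=2\alpha(Q+XQ')\cos\theta\,e_++O_{\mathcal S}(a),\qquad Z_4=-2\alpha XQ\sin\theta\,e_++O_{\mathcal S}(a).
$$

Since $e_+\cdot Je_+=2c\ne0$, the limiting orthogonality relations are

$$
\mu_2\int Q(Q+XQ')\,dX=0,\qquad \mu_1\int XQQ'\,dX=0.
$$

The two integrals equal $\pm\frac12\int Q^2$. So $B^\infty=0$, a contradiction. ∎

## 6. Nonlinear stability in $L^2$

Put $C_1=C_0+4$.

**Proposition 8.** *There is $C_2$ such that the following holds for small $a$. Let $U$ be a smooth solution on $[0,T]$, let $w=U-\bar U$, and suppose $w(0)=\partial_x\psi_0$ with $\psi_0\in C_c^\infty$. If*

$$
\|w\|_\infty\le a^{C_1},\qquad \|w_x\|_\infty\le1\qquad\text{on }[0,T], \tag{6.1}
$$

*then, uniformly in $T$ and $t\in[0,T]$,*

$$
\|w(t)\|_2\le a^{-C_2}e^{\sigma t}\big(\|\psi_0\|_{H^1}+O(a^\infty)\big).
$$

*Proof.* Both (1.1) and (3.2) are in conservation form. Integrating the flux difference in time therefore gives $w=\psi_x$ with $\psi(t)\in H^\infty$.

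The difference $\varphi=\phi-\bar\phi$ solves

$$
-\varphi_{xx}+e^{\bar\phi}(e^\varphi-1)=w_1-\tilde R.
$$

The maximum principle and the energy estimate give, up to $O(a^\infty)$,

$$
\|\varphi\|_\infty\lesssim\|w\|_\infty,\qquad \|\varphi\|_{H^1}\lesssim\min(\|w\|_2,\|\psi\|_2). \tag{6.2}
$$

Consequently,

$$
\psi_t+JH\psi_x=F,\qquad \|F\|_2\lesssim a^{C_1}\|w\|_2+O(a^\infty). \tag{6.3}
$$

**Step 1. An energy inequality.** Write $\mathcal E$ for any term with

$$
\|\mathcal E\|_2\lesssim\|\psi\|_2+a^4\|w\|_2+O(a^\infty).
$$

Let $\rho_\pm=r_\pm-\bar r_\pm$ and $\psi_\pm=\psi_2\pm g\psi_1/\bar n$. By (2.1), (6.2) and (6.3),

$$
\partial_\pm\rho_\pm=-\tfrac12(\partial_x\bar r_\pm)(\rho_++\rho_-)+\mathcal E,
$$

$$
\partial_x\psi_\pm=\rho_\pm+\mathcal E,\qquad \partial_t\psi_\pm=-(u\pm g)\rho_\pm+\mathcal E.
$$

In particular, $\partial_\pm\psi_\mp=\pm2g\rho_\mp+\mathcal E$. This lets us remove the coupling between the two families:

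$$
P_\pm:=\rho_\pm\pm\frac{\partial_x\bar r_\pm}{4g}\psi_\mp\qquad\text{satisfies}\qquad \partial_\pm P_\pm=-\tfrac12(\partial_x\bar r_\pm)P_\pm+\mathcal E.
$$

Define

$$
E=\sum_\pm\int n^{1/2}e^{\ell_\pm}P_\pm^2\,dx+\|\psi\|_2^2\approx\|\psi\|_{H^1}^2.
$$

By (2.1), $(\partial_\pm+u_x)n^{1/2}=\frac12n^{1/2}\partial_xr_\pm$. Together with (4.2), this gives

$$
\frac d{dt}\int n^{1/2}e^{\ell_\pm}P_\pm^2=\int n^{1/2}e^{\ell_\pm}\Big[\big(a^3\kappa_\pm+O(a^4)+\tfrac12\partial_x\rho_\pm\big)P_\pm^2+2P_\pm\mathcal E\Big].
$$

In the term containing $\partial_x\rho_\pm$, replace $P_\pm^2$ by $\rho_\pm^2$. By (6.1), the error is $O(\|\psi\|_2E^{1/2})$. Then integrate $\rho_\pm^2\partial_x\rho_\pm$ by parts. The weight has a bounded derivative, so the result is $O(\|w\|_\infty E)$.

Since $a^3\kappa_\pm\le\sigma$, Young's inequality yields

$$
E'\le\tfrac32\sigma E+Ca^{-3}\|\psi\|_2^2+O(a^\infty). \tag{6.4}
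$$

For solutions of the linear equation (5.1), use $\bar n,\bar u$ in place of $n,u$, and take $\rho_\pm=w_2\pm gw_1/\bar n$. The cubic terms are then absent. So (6.4) holds with no additive error and no smallness assumption.

**Step 2. Closing the estimate.** Continue $\psi$ past $T$ by the linear flow (5.1). Suppose for now that

$$
\sigma\le\gamma\le a^{1/2},\qquad I_1:=\int_0^\infty e^{-2\gamma t}\|\psi\|_{H^1}^2\,dt<\infty. \tag{6.5}
$$

Let $I_0$ be the same integral with the $L^2$ norm. Extend $\psi$ to $t<0$ as $(1+t)_+\psi_0$.

Since $\nu\ne0$, the pair $(\theta,X)\in\mathbb R^2$ is a linear coordinate system on space-time. Increasing $\theta$ by $2\pi$ at fixed $X$ decreases $t$ by $2\pi/\nu$. Define

$$
\psi_z(\theta,X)=\sum_{j\in\mathbb Z}(e^{-zt}\psi)(\theta+2\pi j,X),\qquad z=\gamma+i\tau,\quad|\tau|\le\nu/2.
$$

This transform turns $\partial_x$ into $D$, and $\partial_t+JH\partial_x$ into $z+\mathcal T$. By Parseval's identity, $\int\|\psi_z\|^2d\tau$ is a constant multiple of $\|e^{-\gamma t}\psi\|_{L^2(\mathbb R^2)}^2$. Proposition 6 and (6.3) therefore give

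$$
I_0\lesssim a^8I_1+a^{-2C_0}\|\psi_0\|_{H^1}^2+O(a^\infty).
$$

Integrating (6.4) on $[0,T]$, and its linear version on $[T,\infty)$, gives

$$
\sup_{t\ge0}e^{-2\gamma t}\|\psi\|_{H^1}^2+a^3I_1\lesssim\|\psi_0\|_{H^1}^2+a^{-3}I_0+O(a^\infty).
$$

Substituting the first bound and absorbing $a^5I_1$, we obtain

$$
\sup_{t\ge0}e^{-2\gamma t}\|\psi\|_{H^1}^2+a^3I_1\lesssim a^{-2C_0-3}\|\psi_0\|_{H^1}^2+O(a^\infty). \tag{6.6}
$$

For linear solutions, (6.6) holds from any initial time and with no additive error.

**Step 3. Condition (6.5) holds for $\gamma=\sigma$.** We use Datko's argument [6]. Let $S(t,t_0)$ be the propagator of (5.1) on $H^1$. Let $\gamma_0$ be the infimum of those $\gamma$ for which $e^{-\gamma(t-t_0)}S(t,t_0)$ is bounded uniformly in $t\ge t_0$. For linear solutions,

$$
\frac d{dt}\langle Hw,w\rangle=\langle H_tw,w\rangle=O(a)\|w\|_2^2,\qquad \|\psi_t\|_2\lesssim\|w\|_2.
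$$

Hence $\gamma_0\le Ca$.

Suppose $\gamma_0\ge\sigma$, and put $\tilde S=e^{-\gamma_0(t-t_0)}S$. Letting $\gamma\downarrow\gamma_0$ in (6.6) gives

$$
\|\tilde S\|^2\le C_a,\qquad \int_{t_0}^\infty\|\tilde S(t,t_0)f\|^2dt\le C_a\|f\|^2.
$$

Therefore

$$
(t-t_0)\|\tilde S(t,t_0)f\|^2=\int_{t_0}^t\|\tilde S(t,t')\tilde S(t',t_0)f\|^2dt'\le C_a^2\|f\|^2.
$$

So $\|\tilde S\|\le\frac12$ on all time intervals of some fixed length. This contradicts the definition of $\gamma_0$.

Thus $\gamma_0<\sigma$, and (6.6) applies with $\gamma=\sigma$. ∎

## 7. Formation of the shock

### Proof of Theorem 1

**The data.** Put

$$
L=C_1+2+\tfrac13(2C_2+5),\qquad \delta=a^L,\qquad \epsilon=\delta^N,\qquad x_*=X_*/a.
$$

Choose $\chi\in C_c^\infty$ with $\chi''(0)=-1$ and $|\chi''|\le1$. Set

$$
U_0^a=\bar U(0)+\partial_x\psi_0,\qquad \psi_0=\Big(0,\ \epsilon\delta^2\chi\Big(\frac{x-x_*}\delta\Big)\Big).
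$$

Then (1.2) holds, and $\|\psi_0\|_{H^1}\lesssim\epsilon\delta^{3/2}$.

**The bootstrap.** Define $T_1$ by $\epsilon e^{7\sigma T_1/4}=a^{-1}$. Let $T_2$ be the supremum of the times $T<\min(T_1,T_*)$ such that, on $[0,T]$,

$$
\text{(i) }\|w\|_\infty\le a^{C_1},\qquad\text{(ii) }\|w_x\|_\infty\le1,\qquad\text{(iii) }\|w_x\|_\infty\le a^{-5}\epsilon e^{5\sigma t/2}.
$$

All three inequalities are strict at $t=0$. The continuation criterion gives $T_2<T_*$. We show that $T_2<T_1$, and that only (ii) can become an equality.

By interpolation, Proposition 8 and (iii), on $[0,T_2]$ we have

$$
\|w\|_\infty\lesssim\|w\|_2^{2/3}\|w_x\|_\infty^{1/3}\lesssim a^{C_1+2}\epsilon e^{3\sigma t/2}\le a^{C_1+1}. \tag{7.1}
$$

This improves (i).

Put $q_\pm=e^{2\ell_\pm}(y_\pm-\bar y_\pm)$. Then $|q_+|+|q_-|$ is comparable to $|w_x|$, up to $O(|w|)$. Subtract the Riccati equations (2.1) for $U$ and $\bar U$. Using (4.2), (6.2) and (7.1), we obtain

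$$
\partial_\pm q_\pm=\big(2a^3\kappa_\pm(X)+O(a^4)\big)q_\pm-\tfrac12n^{1/2}e^{-2\ell_\pm}q_\pm^2+O\big(a^6\epsilon e^{3\sigma t/2}\big). \tag{7.2}
$$

Initially, $\|q_\pm\|_\infty\le(1+O(a))\epsilon$ and $q_+(0,x_*)=-(1+O(a))\epsilon$.

Consider first the times when $\epsilon e^{5\sigma t/2}\le a^4$. As long as $\|q_\pm\|_\infty\le3\epsilon e^{5\sigma t/2}$, the quadratic term in (7.2) is $O(a^4)q_\pm$. Integration along characteristics then gives $\|q_\pm\|_\infty\le2\epsilon e^{5\sigma t/2}$. By continuity, this bound holds at all such times. At later times, (ii) gives $\|w_x\|_\infty\le1\le a^{-4}\epsilon e^{5\sigma t/2}$. So (iii) is improved in both cases.

**Growth at the horizon.** Follow the plus characteristic of $U$ starting from $x_*$. By (4.1) and (i), along it

$$
\dot W=a^3\beta\big(Q^2(W)-\tfrac23\big)+O(a^4),\qquad W(0)=X_*+O(a^2).
$$

The function $Q^2-\frac23$ changes from positive to negative at $X_*$. So, for small $a$, the characteristic stays in a fixed neighbourhood of $X=X_*$ on which $a^3\kappa_+\ge\frac{15}{16}\sigma$. There, as long as $q_+<0$, (7.2) gives

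$$
\frac d{dt}(-q_+)\ge\tfrac74\sigma(-q_+)-Ca^6\epsilon e^{3\sigma t/2}.
$$

It follows that

$$
-q_+\ge\tfrac12\epsilon e^{7\sigma t/4}\qquad\text{on }[0,T_2].
$$

Since $q_+=O(1)$ by (ii), we must have $T_2<T_1$. Hence $\|w_x(T_2)\|_\infty=1$. Together with (iii) and $\epsilon\le a^6$, this gives

$$
T_2\approx a^{-3}\log(1/a).
$$

**Breaking.** On $[0,T_2]$ we have $\|U\|_\infty\lesssim a$, so (2.2) gives $y_\pm\le C\sqrt a$. At time $T_2$, one of the norms $\|y_\pm\|_\infty$ is at least some constant $2b>0$ independent of $a$. Therefore

$$
\min_\pm\inf_xy_\pm(T_2)\le-2b.
$$

Lemma 3 now proves (1.3). By continuous dependence on $[0,T_2]$, the hypotheses of Lemma 3 also hold at $T_2$ for all smooth data close to $U_0^a$ in $H^3$. ∎

### Proof of Corollary 2

We may assume $N\ge3$. By (1.2),

$$
\|U_0^a\|_{H^N}\lesssim a^{1/2},\qquad \sum_{j\le N}\|\langle x\rangle^\mu\partial_x^jU_0^a\|_p\lesssim a^{1-\mu-1/p}.
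$$

Fix $a$ so that the sum of these norms is less than $\varepsilon/2$. Cut off $U_0^a$ far from the origin, obtaining $\tilde U_0\in C_c^\infty$. Take $\chi_0\in C_c^\infty$ with $\int\chi_0=1$, and set

$$
U_0=\tilde U_0-\Big(\int\tilde U_0\Big)\Lambda^{-1}\chi_0(x/\Lambda),\qquad \Lambda\gg1.
$$

Since $\mu+1/p<1$, both modifications can be made arbitrarily small in $H^N$ and in the weighted norm. The last assertion of Theorem 1 then applies to $U_0$. ∎

## References

1. J. Bae, J. Choi, B. Kwon, *Formation of singularities in plasma ion dynamics*, arXiv:2012.09657.
2. J. Bae, Y. Kim, B. Kwon, *Structure of singularities for the Euler–Poisson system of ion dynamics*, arXiv:2405.02557.
3. J. Bae, S.-H. Moon, K. Woo, *Emergence of peaked singularities in the Euler–Poisson system*, arXiv:2409.08018.
4. S.-M. Chang, S. Gustafson, K. Nakanishi, T.-P. Tsai, *Spectra of linearized operators for NLS solitary waves*, SIAM J. Math. Anal. 39 (2007).
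5. H. Cui, *The global well-posedness of the Euler–Poisson system for ions in 2D*, arXiv preprint, October 2025.
6. R. Datko, *Uniform asymptotic stability of evolutionary processes in a Banach space*, SIAM J. Math. Anal. 3 (1972).
7. L. Ertzbischoff, C. Jurja, K. Widmayer, *Global dynamics in the 3D pressureless Euler–Poisson system for ions*, arXiv:2606.19177.
8. Y. Guo, L. Han, J. Zhang, *Absence of shocks for one dimensional Euler–Poisson system*, Arch. Ration. Mech. Anal. 223 (2017).
9. Y. Guo, B. Pausader, *Global smooth ion dynamics in the Euler–Poisson system*, Comm. Math. Phys. 303 (2011).
10. M. Ifrim, D. Tataru, *Long time solutions for 1D cubic dispersive equations, Part II: the focusing case*, arXiv:2210.17007.
11. B. Langella, A. Maspero, F. Murgante, S. Terracina, *Transfer of energy for pure-gravity water waves with constant vorticity*, arXiv:2604.08343.
12. D. Lannes, F. Linares, J.-C. Saut, *The Cauchy problem for the Euler–Poisson system and derivation of the Zakharov–Kuznetsov equation*, in Studies in Phase Space Analysis with Applications to PDEs, Birkhäuser, 2013.
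13. P. D. Lax, *Development of singularities of solutions of nonlinear hyperbolic partial differential equations*, J. Math. Phys. 5 (1964).
14. H. Liu, X. Pu, *Justification of the NLS approximation for ion Euler–Poisson equation*, arXiv:1801.07601.
15. Y. Martel, *Asymptotic stability of solitary waves for the 1D cubic-quintic Schrödinger equation with no internal mode*, Probab. Math. Phys. 3 (2022).
16. A. Maspero, F. Murgante, *One dimensional energy cascades in a fractional quasilinear NLS*, arXiv preprint, 2024.
17. T. G. Philbin et al., *Fiber-optical analog of the event horizon*, Science 319 (2008).
18. H. Segur, M. D. Kruskal, *Nonexistence of small-amplitude breather solutions in $\phi^4$ theory*, Phys. Rev. Lett. 58 (1987).
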